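\documentclass[10pt,oneside]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\tr}{\mathrm{tr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem*{rem}{Remark}

\title{Steiner Points Beyond Convexity:\\ Taxis, Servers and Sparse Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \emph{$k$-taxi} problem, an online player controls $k$ taxis in a metric space with $n$ points. The player must send a taxi to each arriving passenger, and pays for the distance driven empty. The \emph{$k$-server} problem is the case in which every ride has length zero. The known competitive ratios for $k$-taxi are exponential in $k$ or depend on the aspect ratio of the space.

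We give a randomized algorithm with competitive ratio $O(\log^2 n)$ for every $k$, which is the optimal dependence on $n$. The ratio is $O(\log n)$ on ultrametrics and $d$ on the $d$-dimensional hypercube. The algorithm draws one random Lipschitz function and then computes one augmenting path per request. We analyze it by the divergence theorem, as Sellke did for the functional Steiner point, with a dual certificate taking the place of convexity. The same argument gives ratio $O(\ell\log^2 n)$ for metrical task systems on a product of $\ell$ spaces. It also shows that chasing convex bodies has ratio $\Theta(s\log(2d/s))$ against $s$-sparse paths in $\R^d$, and $\Theta(rd)$ against paths of $d\times d$ matrices of rank $r$.
\end{abstract}

\section{Introduction}

Let $(S,\delta)$ be a metric space. In a \emph{metrical task system} \cite{BLS92}, a player starts at $x_0\in S$, sees functions $f_1,\dots,f_N:S\to[0,\infty]$ one at a time, and answers $f_t$ with a point $x_t$. The player pays
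\[
\sum_{t=1}^N \delta(x_{t-1},x_t)+\sum_{t=1}^N f_t(x_t),
\]
the \emph{movement cost} plus the \emph{service cost}. Write $\OPT$ for the least cost achievable in hindsight. An algorithm is \emph{$\alpha$-competitive} if its expected cost is at most $\alpha\cdot\OPT$ on every fixed request sequence. On $n$-point spaces the best ratio is $O(\log^2 n)$ \cite{BCLL21,CL22}. It is $\Omega(\log^2n)$ on some spaces and $\Omega(\log n)$ on all of them \cite{BCR23}.

Many online problems are task systems with a huge state space and structured requests, and one wants to know how much the structure helps. Friedman and Linial \cite{FL93} proposed convexity as a test case. In \emph{chasing convex bodies}, $S$ is a $d$-dimensional normed space and each $f_t$ is zero on a closed convex set and infinite elsewhere. In \emph{chasing convex functions}, $f_t$ is any lower semicontinuous convex function. The first finite ratio for all $d$ was $2^{O(d)}$ \cite{BLLS19}. Sellke \cite{Sel20} proved that the \emph{functional Steiner point} achieves $d$ for bodies and $d+1$ for functions in every norm, and \cite{AGTG21} concurrently obtained $O(d)$ in Euclidean space. Christianson \cite{Chr26} recently proved a lower bound $\Omega(d)$ in every norm.

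The central structured problem is the \emph{$k$-server} problem \cite{MMS90}, in which one of $k$ servers must move to each requested point. Its deterministic ratio is $k$ \cite{KP95,CKZ26}. The first polylogarithmic randomized ratio was obtained in \cite{BBMN15}. Mirror descent then gave $O(\log^2k)$ on ultrametrics and $O(\log^2k\log n)$ on $n$-point spaces \cite{BCLLM18}; see \cite{CC26} for efficient algorithms. The existence of an $O(\log^2 k)$-competitive algorithm on every space was recently announced in \cite{OAI26a}. Its efficient version \cite{OAI26b} incurs an additive constant which may be enormous.

In the \emph{$k$-taxi} problem \cite{FRR90}, a request is a pair $(p_t,q_t)$. The player moves a taxi to $p_t$ and pays the distance. That taxi is then relocated to $q_t$ for free. Taking $q_t=p_t$ gives the $k$-server problem. On $n$-point spaces of aspect ratio $\Delta$, the known randomized ratios include $O(2^k\log n)$ \cite{CK19} and $O(\log^3\Delta\,\log^2(nk\Delta))$ \cite{GKP24}; see also \cite{BCN23}. Only very recently was the problem shown to be competitive on all metrics \cite{CHP26}.

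\paragraph{Main Results}
We show that the argument behind the functional Steiner point applies to all of these problems. None of our upper bounds has an additive constant.

\begin{thm}\label{thm:taxi}
For every $k$, the $k$-taxi problem, and hence the $k$-server problem, has a randomized algorithm with competitive ratio
\begin{enumerate}
\item $O(\log^2n)$ on every $n$-point metric space;
\item $O(\log n)$ on every $n$-point ultrametric space;
\item $d$ on every subset of $\{0,1\}^d$ with a weighted Hamming metric.
\end{enumerate}
The algorithm uses a number of arithmetic operations polynomial in the size of the input.
\end{thm}

The first bound is optimal as a function of $n$, since the lower bound of \cite{BCR23} holds for $n-1$ servers. Every space with more than $k$ points has ratio $\Omega(\log k)$ \cite{BCR23}. So the second bound is optimal when $k<n\le k^{O(1)}$, and it gives the conjectured ratio $O(\log k)$ for $k$ servers on such ultrametrics. We do not remove the dependence on $n$. In particular, for servers on a general space our ratio does not improve on that of \cite{OAI26a}. There the gain is an explicit and efficient algorithm with a short proof.

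\begin{thm}\label{thm:mts}
Metrical task systems have a randomized algorithm with competitive ratio
\begin{enumerate}
\item $d+1$ on every subset of $\{0,1\}^d$ with a weighted Hamming metric;
\item $O(s\log(2d/s))$ on such a subset, if each of its points has at most $s$ ones;
\item $O(\ell\log^2n)$ on every product of $\ell$ spaces of at most $n$ points, with the sum metric.
\end{enumerate}
\end{thm}

The general bound $O(\log^2|S|)$ is quadratic in $d$, $s$ and $\ell$ respectively. For the full families of points, the first two bounds match the lower bound $\Omega(\log|S|)$. The third recovers the optimal bound of \cite{BCLL21} at $\ell=1$. As an example, the first gives ratio $O(d)$ for online bisection of $d$ items, where the best bound we know of is $\widetilde O(d^{23/12})$ \cite{BS24}.

Finally we return to convex chasing. Earlier work escapes the linear dependence on $d$ by restricting the requests \cite{AGG20,BBLS23}. We allow all convex requests and restrict the benchmark instead. To compete \emph{against} $S\subseteq\R^d$ means that the offline path must lie in $S$, while the player may move anywhere. Both start at $0$.

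\begin{thm}\label{thm:sparse}
The competitive ratio of chasing convex bodies, or convex functions, is
\begin{enumerate}
\item $\Theta(s\log(2d/s))$ against vectors with at most $s$ nonzero entries, in every norm on $\R^d$ that is invariant under permutations and sign changes;
\item $\Theta(rd)$ against $d\times d$ matrices of rank at most $r$, in every unitarily invariant norm.
\end{enumerate}
\end{thm}

The idea is as follows. Sellke perturbs the offline problem by a random linear function and plays the average of the perturbed optima. His movement cost is a derivative of the offline value with respect to the perturbation. After integration by parts it becomes an increment of that value, and the increments telescope. We perturb by a random Lipschitz function instead. The cost is again bounded by a derivative, provided that the space of perturbations contains a function which vanishes at the relevant point and grows at least as fast as the distance from it. The direction of differentiation can change from one request to the next, because the bound that telescopes does not depend on it.

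Several ingredients come from earlier work. Following a perturbed leader goes back to online learning \cite{KV05}, and regularized work functions appear in \cite{ABBS10}. Our taxi algorithm is the permutation algorithm for online matching \cite{KP93,KMV94} with random prices. For paging it resembles the random priorities of \cite{ACN00}. Our noise rates on trees echo the learning rates of \cite{BCLL21,CL22}. The certificates in Section~\ref{sec:sparse} are the standard subgradients of compressed sensing \cite{CRT06,CR09}, and Appendix~\ref{app:lower} adapts the recursions of \cite{BCR23,Chr26}.

\section{Problem Setup}

\subsection{Notations and Conventions}

The variable $t\le N$ indexes requests. We write $[n]=\{1,\dots,n\}$, and we take $n\ge2$. The directional derivative along $\theta$ is $\partial_\theta$. For a vector $u$ and a set $J$ of coordinates, $u_J$ agrees with $u$ on $J$ and vanishes elsewhere. The weighted Hamming metric is $\delta(x,z)=\sum_i\omega_i|x_i-z_i|$ with $\omega_i>0$. The operator, trace and Frobenius norms of a matrix are $\|\cdot\|_\op$, $\|\cdot\|_\tr$ and $\|\cdot\|_F$. We assume throughout that $\OPT<\infty$.

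\subsection{Reduction to Trees}

Call a rooted tree with $n$ leaves and positive edge lengths \emph{shallow} if its depth is $O(\log n)$ and each edge is at most a quarter as long as the edge above it. We regard it as a metric $\delta_T$ on its leaves. The next statement combines the embedding of \cite{FRT04} with the depth reduction of \cite{BBMN15}.

\begin{prop}\label{prop:embed}
Given an $n$-point metric space $(S,\delta)$, one can sample in polynomial time a shallow tree $T$ with leaf set $S$ such that $\delta\le\delta_T$ and $\E[\delta_T(x,z)]\le O(\log n)\,\delta(x,z)$ for all $x,z$. If $\delta$ is an ultrametric, there is a single such tree with $\delta_T\le O(1)\,\delta$.
\end{prop}

Passing to $\delta_T$ can only increase the player's cost, and it multiplies the expected cost of a fixed offline solution by $O(\log n)$. Thus a ratio $\alpha$ on shallow trees gives $O(\alpha\log n)$ in general and $O(\alpha)$ on ultrametrics. The same holds for products, by embedding each factor.

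\section{Perturbation Schemes}

\begin{defn}
A \emph{scheme} on $(S,\delta)$ consists of a map $\Phi:S\to\R^m$, a symmetric convex body $B\subseteq\R^m$, an even convex function $V:\R^m\to\R$, and numbers $a,b\ge0$. We require that
\[
g_v(x)=\langle v,\Phi(x)\rangle
\]
is $1$-Lipschitz on $S$ for every $v\in B$. A vector $\theta$ is \emph{admissible} if $\theta\in aB$ and $|\partial_\theta V|\le b$ almost everywhere on $B$.
\end{defn}

Put $Z(r)=\int_{rB}e^{-V}$. Our algorithms draw $v$ from the probability measure $\rho$ on $B$ with density $e^{-V}/Z(1)$. Let $\mathbf n$ be the outward Euclidean unit normal of $B$, and let $\sigma$ be the measure on $\partial B$ with surface density $\langle v,\mathbf n\rangle e^{-V}/Z(1)$. Define
\[
\nu=b\rho+a\sigma,\qquad \Lambda=\nu(B).
\]
We call $\Lambda$ the \emph{mass} of the scheme. The measures $\rho$ and $\nu$ are invariant under $v\mapsto-v$.

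\begin{lem}\label{lem:parts}
If $F:B\to[0,\infty)$ is Lipschitz and $\theta$ is admissible, then
\[
\left|\int\partial_\theta F\dd\rho\right|\le\int F\dd\nu .
\]
Moreover $\Lambda\le b+2a\ln\frac{Z(1)}{Z(1/2)}$, and $\Lambda=b+am$ when $V=0$.
\end{lem}

\begin{proof}
The divergence theorem gives
\[
\int_B(\partial_\theta F)e^{-V}=\int_BF(\partial_\theta V)e^{-V}+\int_{\partial B}F\langle\theta,\mathbf n\rangle e^{-V}.
\]
A boundary point $v$ maximizes $\langle\cdot,\mathbf n\rangle$ over $B$, and $\pm\theta\in aB$. Hence $|\langle\theta,\mathbf n\rangle|\le a\langle v,\mathbf n\rangle$, which proves the first claim. The total mass of $\sigma$ is $(\ln Z)'(1)$, and this equals $m$ when $V=0$. In general $\ln Z$ is concave by Pr\'ekopa's theorem, so $(\ln Z)'(1)\le2(\ln Z(1)-\ln Z(1/2))$.
\end{proof}

\begin{defn}
A scheme \emph{exposes} $S$ if for every $x\in S$ there is an admissible $\theta_x$ with
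\begin{equation}\label{eq:expose}
\delta(x,z)\le\langle\theta_x,\Phi(z)-\Phi(x)\rangle\qquad\text{for all }z\in S.
\end{equation}
When $S$ lies in a normed space, the scheme \emph{linearly exposes} $S$ if for every $x\in S$ and every $w$ in the dual unit ball there is an admissible $\theta_{x,w}$ with
\begin{equation}\label{eq:linexpose}
\langle w,z-x\rangle\le\langle\theta_{x,w},\Phi(z)-\Phi(x)\rangle\qquad\text{for all }z\in S.
\end{equation}
\end{defn}

Either property forces $\Phi$ to be injective. We now construct two exposing schemes.

\begin{prop}\label{prop:cube}
A subset of $\{0,1\}^d$ with a weighted Hamming metric is exposed by a scheme of mass $d$.
\end{prop}

\begin{proof}
Take $\Phi(x)=(\omega_ix_i)_i$, $B=[-1,1]^d$, $V=0$, $a=1$ and $b=0$. Then \eqref{eq:expose} holds with equality for $\theta_x=(1-2x_i)_i$.
\end{proof}

A tree embeds in a cube with one coordinate per edge, but that would give mass of order $n$. We instead let many edges share a coordinate, and we concentrate the noise near zero on coordinates that belong to small subtrees.

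\begin{prop}\label{prop:tree}
A product of $\ell$ shallow trees, each with at most $n$ leaves, is exposed by a scheme of mass $O(\ell\log n)$.
\end{prop}

\begin{proof}
Let $H=O(\log n)$ bound the depths. Rank the children of each node in decreasing order of their numbers of leaves. A child of rank $i$ has at most a $1/i$ fraction of its parent's leaves. So the product of the ranks along any path from the root to a leaf is at most $n$.

For a point $x=(x_1,\dots,x_\ell)$, let $J(x)$ be the set of triples $(j,h,i)\in[\ell]\times[H]\times[n]$ such that the $h$-th edge on the path to $x_j$ enters a child of rank $i$. Let $y(x)$ be the vector supported on $J(x)$ whose entries are the lengths of these edges. Set
\[
\Phi(x)=\big(y(x),\|y(x)\|_1\big),\qquad B=[-\tfrac12,\tfrac12]^m,\qquad V(v)=\sum_{j,h,i}8\ln(2i)\,|v_{j,h,i}|.
\]
Edges common to the paths of $x$ and $z$ cancel in $y(x)-y(z)$. Hence $\|y(x)-y(z)\|_1\le\delta(x,z)$, and every $g_v$ is $1$-Lipschitz.

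Take $\theta_x=(-4\cdot\mathbf 1_{J(x)},\,2)$. Then
\[
\langle\theta_x,\Phi(z)-\Phi(x)\rangle=2\langle w,y(z)-y(x)\rangle,
\]
where $w$ equals $-1$ on $J(x)$ and $+1$ elsewhere. Consider a factor with $x_j\ne z_j$. Let $r$ and $r'$ be the lengths of the first edges at which the paths to $x_j$ and $z_j$ differ. These edges enter children of different ranks, so they contribute $r+r'$ to $\langle w,y(z)-y(x)\rangle$. The deeper edges of $x_j$ contribute a nonnegative amount. Those of $z_j$ contribute at least $-r'/3$. The total is therefore at least $\frac23(r+r')$, while the distance from $x_j$ to $z_j$ is at most $\frac43(r+r')$. Summing over $j$ proves \eqref{eq:expose}.

Each $\theta_x$ is admissible with $a=8$ and $b=32\ell(H\ln2+\ln n)$, by the bound on the product of ranks. Finally $Z$ factors over the coordinates. The density proportional to $e^{-8\ln(2i)|u|}$ on $\R$ gives probability $(2i)^{-2}$ to $|u|>1/4$, so
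\[
\frac{Z(1)}{Z(1/2)}\le2\prod_{j,h,i}\big(1-(2i)^{-2}\big)^{-1}\le2e^{\ell H}.
\]
Lemma~\ref{lem:parts} gives $\Lambda=O(\ell\log n)$.
\end{proof}

\section{Competitive Ratio $O(\log^2n)$ for Taxis and Servers}

We view the offline problem as a matching problem. Place one \emph{token} at the starting point of each taxi. After request $t$ is served, place a new token at $q_t$. Serving a request uses up the token on which the chosen taxi stands, so the taxis always stand on the $k$ unused tokens.

A \emph{schedule} for the first $t$ requests is an injective map $\pi$ from $[t]$ to tokens such that $\pi(\tau)$ is placed before request $\tau$ arrives. We identify a token with its location when evaluating $\delta$ or $\Phi$. Moving a taxi early never helps, so $\OPT$ is the minimum of $\sum_{\tau\le N}\delta(\pi(\tau),p_\tau)$ over schedules.

Fix a scheme that exposes $S$. For $v\in B$ define the perturbed offline value
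\begin{equation}\label{eq:A}
A_t(v)=\min_\pi\sum_{\tau\le t}\Big(\delta(\pi(\tau),p_\tau)+g_v(\pi(\tau))-g_v(p_\tau)\Big).
\end{equation}
Call a schedule \emph{$v$-optimal} if it attains this minimum. The next lemma is the usual augmenting path property of minimum cost matchings.

\begin{lem}\label{lem:augment}
Let $\pi$ be $v$-optimal for the first $t-1$ requests. Then some $v$-optimal schedule for the first $t$ requests uses all the tokens of $\pi$ and exactly one more. It is obtained from $\pi$ by a cheapest augmenting path.
\end{lem}

\begin{proof}
Let $\pi'$ be $v$-optimal for $t$ requests, and view both schedules as matchings. Their symmetric difference is a disjoint union of alternating paths and cycles. Request $t$ is its only request of degree one. So the component $P$ containing $t$ is a path that ends at a token not used by $\pi$. Let $Q$ be the union of the other components. Then $\pi\triangle Q$ is a schedule for $t-1$ requests, and it costs at least as much as $\pi$. The cost is a sum over edges, so $\pi'=(\pi\triangle P)\triangle Q$ costs at least as much as $\pi\triangle P$. Hence $\pi\triangle P$ is $v$-optimal.
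\end{proof}

Our algorithm draws $v\sim\rho$ once. It maintains a $v$-optimal schedule by Lemma~\ref{lem:augment}, breaking ties by a fixed rule. It serves request $t$ with the taxi standing on the one new token, which we call $z_t(v)$. By induction, the tokens used by the algorithm are exactly those used by its current schedule. So there is a taxi on $z_t(v)$.

\begin{thm}\label{thm:taxigeneral}
If a scheme of mass $\Lambda$ exposes $S$, this algorithm is $\Lambda$-competitive for every $k$.
\end{thm}

\begin{proof}
Every summand in \eqref{eq:A} is nonnegative, because $g_v$ is $1$-Lipschitz. Deleting the last request from a schedule therefore shows that
\[
F_t=A_t-A_{t-1}\ge0\qquad\text{on }B.
\]
The function $A_t$ is a minimum of finitely many affine functions of $v$. Wherever it is differentiable, its gradient is $\sum_{\tau\le t}(\Phi(\pi(\tau))-\Phi(p_\tau))$ for any $v$-optimal $\pi$. This expression depends only on the set of tokens that $\pi$ uses. By Lemma~\ref{lem:augment}, for almost every $v$,
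\[
\nabla F_t(v)=\Phi(z_t(v))-\Phi(p_t).
\]
Let $\theta$ be the vector given by \eqref{eq:expose} at the point $p_t$. It does not depend on $v$. The cost of request $t$ is $\delta(p_t,z_t(v))\le\partial_\theta F_t(v)$, so Lemma~\ref{lem:parts} yields
\[
\E\big[\delta(p_t,z_t(v))\big]\le\int F_t\dd\nu.
\]
Since $A_0=0$, the total expected cost is at most $\int A_N\dd\nu$. Substituting an unperturbed optimal schedule into \eqref{eq:A} gives $A_N(v)+A_N(-v)\le2\,\OPT$. By symmetry of $\nu$ we conclude that $\int A_N\dd\nu\le\Lambda\cdot\OPT$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:taxi}]
For part 3 use Proposition~\ref{prop:cube}. For parts 1 and 2 use Proposition~\ref{prop:tree} with $\ell=1$, followed by Proposition~\ref{prop:embed}. In both schemes $\rho$ is a product of explicit one-dimensional laws. Request $t$ needs one shortest path computation in a graph with $k+2t-1$ vertices.
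\end{proof}

\section{Task Systems and Convex Functions}

In this section one of the following holds.
\begin{itemize}
\item[(M)] $S$ is finite, the scheme exposes $S$, and the requests are arbitrary.
\item[(C)] $S$ is a closed subset of a finite-dimensional normed space $X$, and the scheme linearly exposes $S$. For some $\gamma<1$, every $g_v$ with $v\in B$ is $\gamma$-Lipschitz. The requests are convex and lower semicontinuous on $X$.
\end{itemize}
Let $o\in S$ be the starting point, and translate $\Phi$ so that $\Phi(o)=0$. In both cases $\OPT$ refers to paths in $S$.

\subsection{The Work Function}

Define the work function on $S$ by $W_0=\delta(o,\cdot)$ and
\begin{equation}\label{eq:work}
W_t(x)=\min_{y\in S}\big(W_{t-1}(y)+f_t(y)+\delta(y,x)\big).
\end{equation}
Each $W_t$ is $1$-Lipschitz, $W_0\le W_1\le\cdots$, and $\min W_N=\OPT$. For a function $U$ on $S$, write
\[
U^*(v)=\min_{x\in S}\big(U(x)-g_v(x)\big),
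\]
and call a minimizer a \emph{leader} of $U$. Let $x_t(v)$ denote a leader of $W_t$. Leaders exist by finiteness in case (M). In case (C) they exist and lie within distance $W_t(o)/(1-\gamma)$ of $o$, because $W_t\ge W_0$.

The function $U^*$ is concave, and every leader $x$ gives a supergradient $-\Phi(x)$. As $\Phi$ is injective, for almost every $v$ the leader is unique and $\nabla U^*(v)=-\Phi(x)$.

\begin{prop}\label{prop:work}
On $B$ we have $0=W_0^*\le W_1^*\le\cdots$ and $W_N^*(v)+W_N^*(-v)\le2\,\OPT$. For $v$ in the interior of $B$ we have $x_0(v)=o$ and
\[
f_t(x_t(v))\le W_t^*(v)-W_{t-1}^*(v).
\]
\end{prop}

\begin{proof}
The first claim follows from $g_v\le W_0$ and the monotonicity of $W_t$. For the second, evaluate at a minimizer of $W_N$. For interior $v$ the Lipschitz constant of $g_v$ is less than $1$, so $x_0(v)=o$.

Now let $x=x_t(v)$, and let $y$ attain the minimum in \eqref{eq:work}. Then $W_t(x)\ge W_t(y)+\delta(y,x)$. If $y\neq x$, then $y$ would be strictly better than the leader $x$. So $y=x$, and
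\[
W_t^*(v)=W_{t-1}(x)-g_v(x)+f_t(x)\ge W_{t-1}^*(v)+f_t(x).\qedhere
\]
\end{proof}

\subsection{The Movement of the Leader}

\begin{lem}\label{lem:move}
In case (M) let $c=\delta$. In case (C) let $c(x,z)=\langle w,z-x\rangle$, for any $w$ in the dual unit ball. Then
\[
\int c\big(x_{t-1}(v),x_t(v)\big)\dd\rho\le\int\big(W_t^*-W_{t-1}^*\big)\dd\nu.
\]
\end{lem}

\begin{proof}
We prove this for any two functions $U\le U'$ on a finite set, in place of $W_{t-1}\le W_t$. Infinite $S$ is treated by approximation in Appendix~\ref{app:limit}.

The function $c$ satisfies the triangle inequality, and the right side is additive. We may therefore raise $U$ to $U'$ one point at a time, and assume that they differ only at $x$. Let $y(v)$ and $y'(v)$ be their leaders, and put $F=(U')^*-U^*\ge0$. For almost every $v$,
\[
\nabla F(v)=\Phi(y(v))-\Phi(y'(v)),
\]
and either $y(v)=x$ or $y'(v)=y(v)$. Let $\theta$ be the vector given by \eqref{eq:expose} or \eqref{eq:linexpose} at $x$. In both alternatives $c(y(v),y'(v))\le-\partial_\theta F(v)$. Now apply Lemma~\ref{lem:parts}.
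\end{proof}

\begin{thm}\label{thm:leader}
In case (M), draw $v\sim\rho$ once and play $x_t(v)$. In case (C), play $\bar x_t=\int x_t(v)\dd\rho$. In either case the expected movement cost is at most $\Lambda\cdot\OPT$, and the expected service cost is at most $\OPT$.
\end{thm}

\begin{proof}
In case (M), summing Lemma~\ref{lem:move} over $t$ bounds the movement by $\int W_N^*\dd\nu$. Proposition~\ref{prop:work} bounds the service cost by $\int W_N^*\dd\rho$. By symmetry these are at most $\Lambda\cdot\OPT$ and $\OPT$.

In case (C), at time $t$ choose $w$ with $\langle w,\bar x_t-\bar x_{t-1}\rangle=\|\bar x_t-\bar x_{t-1}\|$. Jensen's inequality gives $f_t(\bar x_t)\le\int f_t(x_t(v))\dd\rho$. The same two sums finish the proof.
\end{proof}

\begin{rem}
Take $S=X$, $\Phi(x)=x$ and $V=0$, and let $B$ be the dual ball of radius $\gamma$. Then $\theta_{x,w}=w$ gives $\Lambda=d/\gamma$. As $\gamma\to1$, this is the functional Steiner point of \cite{Sel20} with its ratio $d+1$.
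\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:mts}, parts 1 and 3]
Apply Theorem~\ref{thm:leader} with Proposition~\ref{prop:cube}, and with Propositions~\ref{prop:tree} and~\ref{prop:embed}, respectively.
\end{proof}

\section{Sparse and Low Rank Paths}\label{sec:sparse}

Both schemes in this section append one convex coordinate to $x$. Its subgradients absorb the part of $w$ that is spread over many directions.

\begin{prop}\label{prop:sparse}
In any norm on $\R^d$ invariant under permutations and sign changes, the $s$-sparse vectors are linearly exposed by a scheme of mass $O(s\log(2d/s))$ with $\gamma=1/2$.
\end{prop}

\begin{proof}
Rescale so that the indicator vector of $s$ coordinates has norm $s$. Averaging over sign changes and permutations gives
\begin{equation}\label{eq:sym}
\|u_J\|_1\le\|u\|\qquad\text{whenever }|J|\le s.
\end{equation}
Hence $\|u\|_1\le2\|u\|$ for $2s$-sparse $u$. Define a norm $|v|=\sup\{\langle v,u\rangle:u\text{ is $2s$-sparse},\ \|u\|\le1\}$, and note that $|v|\le2\|v\|_\infty$. Set
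\[
\Phi(x)=(x,\|x\|_1),\qquad B=\{|v|\le\tfrac14\}\times[-\tfrac18,\tfrac18],\qquad V(v,\lambda)=L\|v\|_1,
\]
with $L=16\ln(2d/s)$. Every perturbation is $\frac12$-Lipschitz on $S$.

Fix $x$ with support $J$, and fix $w$ in the dual unit ball. Let $I$ index the $s$ largest entries of $w$ in absolute value. Then $\|w_I\|_1\le s$, and $|w_i|\le1$ outside $I$. With $T=I\cup J$, every $z$ satisfies
\[
\langle w_{T^c},z-x\rangle\le\|z_{J^c}\|_1\le\|z\|_1-\|x\|_1-\langle\sgn x,z-x\rangle.
\]
So \eqref{eq:linexpose} holds for $\theta=(\theta',1)$ with $\theta'=w_T-\sgn x$. We have $|\theta'|\le3$ and $\|\theta'\|_1\le3s$, so we may take $a=12$ and $b=3sL$.

The body $\frac12B$ contains $[-\frac1{16},\frac1{16}]^{d+1}$. Therefore
\[
\frac{Z(1)}{Z(1/2)}\le2\big(1-e^{-L/16}\big)^{-d}=2\Big(1-\frac s{2d}\Big)^{-d}\le2e^s,
\]
and Lemma~\ref{lem:parts} gives the stated mass.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mts}, part 2]
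The map $y(x)=(\omega_ix_i)_i$ embeds $S$ isometrically into the $s$-sparse vectors of $\ell_1^d$. Moreover $\delta(x,z)=\langle w,y(z)-y(x)\rangle$ for $w=(1-2x_i)_i$. So the scheme of Proposition~\ref{prop:sparse} exposes $S$, and Theorem~\ref{thm:leader} applies.
\end{proof}

\begin{prop}\label{prop:rank}
In any unitarily invariant norm, the $d\times d$ matrices of rank at most $r$ are linearly exposed by a scheme of mass $O(rd)$ with $\gamma=1/2$.
\end{prop}

\begin{proof}
Rescale so that an orthogonal projection of rank $r$ has norm $r$. Applying \eqref{eq:sym} to singular values gives $\|u\|_\tr\le2\|u\|$ when $u$ has rank at most $2r$. Set
\[
\Phi(x)=(x,\|x\|_\tr),\qquad B=\{\|v\|_\op\le\tfrac18\}\times[-\tfrac18,\tfrac18],\qquad V(v,\lambda)=\tfrac L2\|v\|_F^2,
\]
with $L=4096d$. Every perturbation is $\frac12$-Lipschitz on $S$.

The $r$ largest singular values of a dual unit vector $w$ sum to at most $r$. So $w=w'+w''$ with $\|w'\|_\tr\le r$ and $\|w''\|_\op\le1$. Let $x=U_1DU_2^\top$ be a reduced singular value decomposition. Let $P$ and $Q$ project onto the orthogonal complements of the column and row spaces of $x$. Then $U_1U_2^\top+Pw''Q$ is a subgradient of the trace norm at $x$. Hence \eqref{eq:linexpose} holds for $\theta=(\theta',1)$ with
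\[
\theta'=w-Pw''Q-U_1U_2^\top=w'+(I-P)w''+Pw''(I-Q)-U_1U_2^\top.
\]
Each of the four terms has trace norm at most $r$. We may thus take $a=32r$ and $b=Lr/2$.

A standard Gaussian matrix $G$ has $\E\|G\|_\op\le2\sqrt d$. By Markov's inequality, $\|G/\sqrt L\|_\op\le\frac1{16}$ with probability at least $\frac12$. So $Z(1)/Z(1/2)\le4$, and the mass is $O(r)+O(rd)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
The upper bounds follow from Theorem~\ref{thm:leader} and the two propositions. The matrices supported on the first $r$ rows form an $rd$-dimensional subspace of $S$. By \cite{Chr26}, chasing convex bodies in any $D$-dimensional normed space has ratio $\Omega(D)$. Requesting bodies in this subspace proves the lower bound in part 2. The lower bound in part 1 is proved in Appendix~\ref{app:lower}.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:move} for Infinite $S$}\label{app:limit}

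Let $S_1\subseteq S_2\subseteq\cdots$ be finite subsets of $S$ which contain $o$ and have dense union. The finite case applies to the restrictions of $W_{t-1}$ and $W_t$ to $S_j$. Their conjugates take values in $[0,W_t(o)]$. By continuity they converge to $W_{t-1}^*$ and $W_t^*$ at every point of $B$.

The restricted leaders lie in the compact ball of radius $W_t(o)/(1-\gamma)$ about $o$, and each of their limit points is a leader on $S$. Hence they converge whenever the leader on $S$ is unique, which holds for almost every $v$. Both sides of the inequality now converge by bounded convergence. \qed

\section{The Lower Bound for Sparse Paths}\label{app:lower}

Fix $n\ge n_0$, where $n_0$ is a large absolute constant. Let $\Sigma$ be the probability simplex in $\R^n$. A \emph{$j$-instance} is a random sequence of nonempty compact convex sets in $(\R^n)^j$, with finitely many outcomes and with last set $\{0\}$. Each request also \emph{marks} one coordinate in each of the $j$ blocks. The player is charged only for the absolute changes in the marked coordinates. An offline path is \emph{legal} if its points have at most two nonzero coordinates per block. The instance has \emph{value} $\lambda$ if every online player pays at least $\lambda$ in expectation, while every outcome is served by a legal path of $\ell_\infty$-length at most $1$.

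It suffices to bound the offline length in expectation, at an arbitrarily small loss in value. Indeed, we can run independent copies until their offline lengths add up to a large threshold, and then rescale. The overshoot is bounded, and Wald's identity bounds the player's cost.

\begin{lem}\label{lem:instance}
For every $j\ge1$ there is a $j$-instance of value $\Omega(j^2\log n)$.
\end{lem}

\begin{proof}
For $j=1$, request $\Sigma$. Then force $n-1$ coordinates to zero one at a time in random order, marking each when it is forced, and finally request $\{0\}$. The player pays at least $\sum_{i=2}^n1/i$ in expectation. A $1$-sparse path of length $2$ serves the sequence. This gives value at least $\frac14\ln n$.

Now take a $j$-instance of value $\lambda\ge\frac14\ln n$. Suppose it has at most $T$ requests, all in the $\ell_1$-ball of radius $R$. Put $M=\lceil\lambda\rceil+1$, and choose $\varepsilon\le1/(2RT)$ with $1/\varepsilon$ an integer. For an old request $K$ and $i\in[n]$, define the convex set
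\[
K^i=\{(Mp,z):p\in\Sigma,\ z\in\varepsilon p_iK\}.
\]
It marks coordinate $i$ of the new block and keeps the old marks. In a \emph{round}, we draw $i$ uniformly and run $1/\varepsilon$ independent copies of the old instance, with each $K$ replaced by $K^i$. An \emph{epoch} consists of $3Mn$ rounds. The new instance requests $M\Sigma\times\{0\}$, then runs many epochs, and then requests $\{0\}$. The first and last requests add only $2M$ to the offline length, which becomes negligible.

\smallskip\noindent\emph{Online cost.} Consider one round. Let $p^0$ be the player's weights before $i$ is drawn, and let $D$ be the total variation of $p_i$ during the round. The new block costs $MD$.

Within a copy, write $z=\varepsilon p_iy$ with $y\in K$. Then $y$ is an online player for the old instance. Let $q\ge p^0_i-D$ be the value of $p_i$ at the start of the copy, and let $D'$ be its variation during the copy. Replacing $p_i$ by $q$ changes the cost in the old blocks by at most $2\varepsilon RTD'\le D'$. Given the past, the modified cost has expectation at least $\varepsilon q\lambda$. So the expected cost of the round is at least
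\[
M\,\E D+\lambda\big(\E p_i^0-\E D\big)-\E D\ge\lambda/n.
\]
An epoch therefore costs at least $3M\lambda$.

\smallskip\noindent\emph{Offline cost.} Let $i^*$ be the index drawn least often in the last $Mn$ rounds of an epoch. Its expected count is at most $M-c\sqrt{M\ln n}$ for an absolute $c>0$. To see this, note that $M\ge\frac14\ln n$. The standard lower bound on binomial tails then shows that each count is at most $M-2c\sqrt{M\ln n}$ with probability $\Omega(n^{-1/2})$. The counts are negatively associated, so with probability at least $\frac12$ one of them is this small. The least count never exceeds $M$.

The offline path starts the epoch with $p$ at a vertex of $\Sigma$. During the first $2Mn$ rounds it slides along an edge to the vertex $i^*$. In each copy it uses $z=\varepsilon p_iy$, where $y$ is a legal path of length at most $1$. The resulting path is legal.

In a round that starts with $p_i=q$, we slide $Mp$ by $\ell_\infty$-distance $q$, or less if it arrives. To do so, assign to the steps of each copy weights $\eta$ that sum to $1$ and dominate the step lengths of $y$. Slide by at most $q\varepsilon\eta$ in a step of weight $\eta$. In that step the old blocks move by at most
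\[
\varepsilon\eta\,q(1+1/M)+\varepsilon R\cdot q\varepsilon\eta/M\le\varepsilon\eta\,q(1+2/M).
\]
So the round has $\ell_\infty$-length at most $q(1+2/M)$.

Let $Y$ be the sum of $q$ over the first $2Mn$ rounds. These rounds are independent of $i^*$ and of the starting vertex. Each $q$ has conditional mean $1/n$ and conditional second moment at most $1/n$. Hence $\E Y=2M$ and $\operatorname{Var}Y\le2M$. Any unfinished part of the slide is done at once, at expected cost
\[
\E(M-Y)_+\le\frac{\E(Y-2M)^2}{4M}\le\frac12.
\]
After that we pay at most $1$ in each round that draws $i^*$, and nothing in the others. The expected length of an epoch is thus at most
\[
2M+4+\tfrac12+M-c\sqrt{M\ln n}\le3M-\tfrac c2\sqrt{M\ln n},
\]
provided $n_0$ is large.

The new value is therefore $\lambda+\Omega(\sqrt{\lambda\ln n})$. So $\sqrt\lambda$ grows by $\Omega(\sqrt{\ln n})$ at each level, and the lemma follows.
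\end{proof}

Normalize the norm as in Proposition~\ref{prop:sparse}. We may assume $d\ge n_0$. For $s=1$ use the $1$-instance with $n=d$, whose offline path is $1$-sparse. For $s\ge2$ take
\[
j=\min(\lfloor s/2\rfloor,\lfloor d/n_0\rfloor)=\Omega(s),\qquad n=\lfloor d/j\rfloor\ge n_0.
\]
Legal paths are then $s$-sparse. By \eqref{eq:sym}, the norm of each online step is at least its marked cost. An offline step has at most $2s$ nonzero coordinates, so its norm is at most $2s$ times its $\ell_\infty$-norm. By Lemma~\ref{lem:instance}, the competitive ratio is
\[
\Omega\left(\frac{j^2\log n}{s}\right)=\Omega\big(s\log(2d/s)\big).
\]
This completes the proof of Theorem~\ref{thm:sparse}. \qed

\end{document}
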